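# Lawrence–Krammer–Bigelow representations at roots of unity have arithmetic image

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ be a root of unity of order $d\ge2$ and let $t$ be any root of unity. We prove that the image of the braid group $B_n$ under the $\ell$-th Lawrence representation at $(x,t)$ is an arithmetic group whenever $n\ge 2\ell d+1$. For $\ell=1$ this is the theorem of A'Campo and Venkataramana on the Burau representation. The case $\ell=2$ is the Lawrence–Krammer–Bigelow representation. Our theorem includes the parameters at which the representation is reducible, and it also covers the two-row Jones representations in the same range.

## 1. Introduction

Consider a representation over a number field that preserves a lattice, and regard it as a representation over $\mathbb Q$. Its image is *arithmetic* if it has finite index in the integral points of its Zariski closure. Griffiths and Schmid [GS] asked whether monodromy groups are arithmetic. They need not be [DM], so the question has to be decided family by family.

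We treat the Lawrence representations $L_{n,\ell}(x,t)$ of $B_n$ [La]. These describe the monodromy on the twisted homology of the space of $\ell$ points in an $n$-punctured disc. They have dimension $\binom{n+\ell-2}{\ell}$. We normalise the parameters so that, for $n\geq 3$, the generators $\sigma_i$ have eigenvalues $(-x)^kt^{k(k-1)/2}$, $0\le k\le \ell$. Other conventions invert the parameters or change the sign of $t$, which does not affect Theorem A.

**Previous results.** The case $\ell=1$ is the Burau representation.

- A'Campo [A] proved arithmeticity for $x=-1$.
- For small $n$ there are both arithmetic and non-arithmetic cases [DM, Mc].
- Venkataramana [V1], answering a question of McMullen in this range, proved arithmeticity when $x$ has order $d\ge3$ and $n\ge 2d+1$. He extended this to the Gassner representation [V2].
- Menet and Nguyen [MN] weakened his hypotheses, including the bound on $n$.

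For $\ell\ge2$ there are results on faithfulness [Bi, Kr], irreducibility [JK, LTV] and density [Mn, St]. There are also density theorems for related quantum representations [FLW, Ha]. I know of no previous arithmeticity theorem for $\ell\ge2$, outside degenerate cases that reduce to $\ell=1$.

**New results.** The representation $L_{n,\ell}$ is the space of highest weight vectors in the level $\ell$ weight space $A_{n,\ell}$ of a tensor product of $n$ quantum Verma modules (Section 2).

**Theorem A.** *Let $x$ be a root of unity of order $d\geq2$, let $t$ be any root of unity, and let $n\ge2\ell d+1$. Then $B_n$ has arithmetic image on $L_{n,\ell}(x,t)$, and on every subquotient of $A_{n,\ell}(x,t)$. In particular, the Lawrence–Krammer–Bigelow representation has arithmetic image for $n\ge4d+1$.*

The Lawrence representation has several non-isomorphic integral forms. The theorem holds for all of them.

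**Theorem B.** *Suppose in addition that $\ell\ge2$ and*
$$t^j\ne1\ \ (1\le j\le\ell),\qquad xt^j\neq1\ \ (0\le j<\ell),\qquad x^nt^j\ne1\ \ (\ell-1\le j\le2\ell-2).$$
*Then $L_{n,\ell}(x,t)$ has a nondegenerate invariant Hermitian form $h$ over $\mathbb Q(x,t)$, of Witt index at least $2$. The image of $B_n$ is commensurable with the group of integral points of $\mathrm{SU}(h)$.*

**Corollary C.** *At a root of unity of order $d\ge2$, the Hecke algebra Specht module of shape $(n-\ell,\ell)$ and its simple quotient give arithmetic images of $B_n$ for $n\ge2\ell d+1$.*

The hypothesis $x\ne1$ is necessary (Section 8). I do not claim that the bound on $n$ is optimal. The unitary representations of $\mathrm{SU}(2)$ topological quantum field theory lie outside the range of Corollary C.

**Method.** Lacabanne, Tubbenhauer and Vaz [LTV] study $L_{n,\ell}$ through Howe duality. They realise it in a polynomial model as a span of products of $2\times2$ determinants. They prove irreducibility by separating vectors with commuting Casimir operators, which are the infinitesimal full twists.

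We use this scheme at parameters that they exclude, where the full twists are no longer diagonalisable. The nilpotent parts of $\ell$ commuting twists multiply to an operator of rank one, which singles out a composition factor $D_\ell$. Cabled Brunnian braids then give unipotents $g$ with $g-1$ of rank two, and these force arithmeticity on $D_\ell$. Finally, the determinant description accounts for all other composition factors. For $\ell=1$, the use of a full twist on $d$ strands goes back to [V1].

**Quoted theorems.** We use three results on algebraic groups.

**(U)** (Bass–Milnor–Serre, Tits, Vaserstein, Raghunathan, Venkataramana; see [V2, §2].) Let $G$ be absolutely almost simple of $k$-rank at least $2$ over a number field $k$. Let $H^\pm$ be the unipotent radicals of two opposite proper parabolic $k$-subgroups. A subgroup of $G(\mathcal O_k)$ containing finite index subgroups of both $H^\pm(\mathcal O_k)$ has finite index.

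**(T)** ([Ka, Theorem 1.5].) A connected irreducible algebraic subgroup of $\mathrm{SL}_r(\mathbb C)$ containing a transvection is $\mathrm{SL}_r$ or a conjugate of $\mathrm{Sp}_r$.

**(M)** (Margulis [Mg, Chapter VIII].) Let $\Delta$ be an arithmetic subgroup of a connected semisimple $\mathbb Q$-group $G$ whose $\mathbb Q$-simple factors have $\mathbb Q$-rank at least $2$. Every homomorphism $\Delta\to\mathrm{GL}_r(\mathbb Q)$ comes, on a finite index subgroup, from an algebraic representation of the simply connected cover of $G$. In particular, the Zariski closure of its image has dimension at most $\dim G$. If $G$ is $\mathbb Q$-simple, every normal subgroup of $\Delta$ is central or of finite index.

## 2. The polynomial model

Give strand $p$ a *colour* $x_p$. In this section we work over $\Lambda=\mathbb Z[t^{\pm1},x_1^{\pm1},\dots,x_n^{\pm1}]$. Put
$$[a]=1+t+\dots+t^{a-1},\qquad (z)_r=\prod_{0\le i<r}(1-zt^i),$$
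and write $\binom{a}{r}_t$ for the Gaussian binomial coefficient.

A strand of colour $x$ carries $V=\Lambda[y]$, with
$$Ey^a=[a]y^{a-1},\qquad Fy^a=(1-xt^a)y^{a+1}.$$
The degree $|u|$ of a homogeneous vector is its *level*. The *charge* $X_M$ of a tensor product $M$ of such spaces is the product of its colours. On $M\otimes N$ put
$$E(u\otimes v)=t^{|v|}Eu\otimes v+u\otimes Ev,\qquad F(u\otimes v)=X_Nt^{|v|}Fu\otimes v+u\otimes Fv.\tag{1}$$
The divided powers $E^{(r)}=E^r/[r]!$ are defined over $\Lambda$. The braiding $c:M\otimes N\to N\otimes M$ is
$$c(u\otimes v)=\sum_{r\ge0}(X_Mt^{|u|})^{|v|-r}\,E^{(r)}v\otimes F^ru.\tag{2}$$
Expanding powers of (1) by the $t$-binomial theorem shows that (2) equals the composite of the crossings of the individual strands. For two strands, the left one of colour $x$, it reads
$$c(y^a\otimes y^b)=\sum_{r=0}^b\binom br_t(xt^a)^{b-r}(xt^a)_r\;y^{b-r}\otimes y^{a+r}.\tag{3}$$

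This is the standard $R$-matrix of [LTV, §4.2] for highest weights $\lambda_p$. To match the conventions, put $t=v^2$ and $x_p=v^{-2\lambda_p}$, multiply $m_{k_1}\otimes\dots\otimes m_{k_n}$ by $v^{\sum_{p<p'}k_p(k_{p'}-\lambda_{p'})}$, and reverse the order of the factors. Thus $c$ is invertible, satisfies the coloured braid relations and commutes with $E$. The generator $\sigma_i$ acts by $c$ in positions $i,i+1$ and exchanges their colours.

Let $A_\ell=A_{n,\ell}$ be the level $\ell$ part of $V^{\otimes n}$, with its basis of monomials $y^k=y_1^{k_1}\cdots y_n^{k_n}$. Let $L_\ell=\ker E\cap A_\ell$. For equal colours, $L_\ell$ is generically isomorphic to Lawrence's homological representation [JK, Ko, Mt]. At special parameters, $L_\ell$ always means the specialisation of this $\Lambda$-module. Level one does not involve $t$:
$$\sigma_iy_i=y_{i+1},\qquad \sigma_iy_{i+1}=x_iy_i+(1-x_i)y_{i+1}.$$
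The vectors $a_i=y_i-y_{i+1}$ form a basis of $L_1$. They are the determinants of [LTV] in an affine coordinate.

**Two formulas.** By (1), $(EF-tFE)u=(1-Xt^{2|u|})u$ on a space of charge $X$. Hence $Eu=0$ implies
$$E^{(s)}F^ru=\binom rs_t\,(Xt^{2|u|+r-s})_s\,F^{r-s}u,\tag{4}$$
which is zero for $s>r$. Also, $\sum_k u_k\otimes y^k$ is killed by $E$ exactly when
$$[k+1]u_{k+1}=-t^kEu_k\quad\text{for all }k.\tag{5}$$
The solution is $u_k=(-1)^kt^{k(k-1)/2}E^{(k)}u_0$. So setting $y_n=0$ is an isomorphism $L_\ell\to A_{n-1,\ell}$.

**A bilinear form.** Declare the monomials orthogonal, with
$$(y^k,y^k)=\prod_p\frac{[k_p]!}{(x_p)_{k_p}\,(x_{p+1}\cdots x_n)^{k_p}}.\tag{6}$$
By (1), $E$ and $F$ are adjoint. Moreover $(\beta u,v)=(u,\beta^{\rm rev}v)$, where $\beta^{\rm rev}$ is the braid word read backwards. Indeed, by (3), both $(c(y^a\otimes y^b),y^{b-r}\otimes y^{a+r})$ and $(y^a\otimes y^b,c(y^{b-r}\otimes y^{a+r}))$ equal
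$$\frac{t^{a(b-r)}[b]!\,[a+r]!}{[r]!\,(x_1)_a\,(x_2)_{b-r}}.$$

Let the bar denote inversion of $t$ and of all colours.

**Lemma 1.** *For a colour-preserving braid $\beta$, we have $\overline{\operatorname{tr}(\beta|A_\ell)}=\operatorname{tr}(\beta^{-1}|A_\ell)$.*

*Proof.* Let $J$ be the bar-semilinear map that reverses the order of the tensor factors in each monomial. By (1), $JEJ=t^{1-\ell}E$ on level $\ell$. So $c'=JcJ$ commutes with $E$.

On two strands, let $\mathrm{ev}_i$ set $y_i=0$. On level $\ell$, (3) gives $\mathrm{ev}_2\,c=x^\ell\,\mathrm{ev}_1$, and hence $\mathrm{ev}_1\,c'=x^{-\ell}\mathrm{ev}_2$. Thus $\mathrm{ev}_2(cc'-1)=0$. By induction on the level, $cc'-1$ takes values in $\ker E$, on which $\mathrm{ev}_2$ is injective. So $c'=c^{-1}$ and $J\sigma_iJ=\sigma_{n-i}^{-1}$.

The substitution $\sigma_i\mapsto\sigma_{n-i}$ is conjugation by the half twist. Therefore $\overline{\operatorname{tr}\beta}=\operatorname{tr}((\beta^{-1})^{\rm rev})$. By (6), reversal preserves traces. ∎

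## 3. A distinguished composition factor

In Sections 3–6 we assume the following.

> **$(H_\ell)$** The parameter $t$ is a root of unity. The colours are roots of unity different from $1$. Exactly the first $n_0$ colours equal $x$, which has order $d$, and $n_0\ge2\ell d+1$.

Several colours are needed even to prove Theorem A. Put $K_1=\mathbb Q(x_1,\dots,x_n)$ and $K=K_1(t)$, and let $K^+$ be the real subfield of $K$. Let $B\subset B_n$ be the group of colour-preserving braids. It contains the pure braid group $P_n$, whose standard generators we denote by $A_{ij}$.

Divide the first $2\ell d$ strands into $2\ell$ consecutive *clusters* of size $d$. Each cluster carries $W=V^{\otimes d}$, which has charge $1$. Write $W_j$ for its level $j$ part, and put
$$\omega=F1=(1-x)\sum_{i=1}^dx^{d-i}y_i,\qquad \varepsilon=E|_{W_1}:W_1\to K.$$
Then $\varepsilon(y_i)=1$ and $\varepsilon(\omega)=0$.

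For a set $R$ of clusters, let $\omega_R$ be the tensor with $\omega$ in the clusters of $R$ and $1$ elsewhere. Let $\varepsilon_R$ be the functional that applies $\varepsilon$ to the level one component of each cluster in $R$ and takes constant terms elsewhere.

Braids of clusters act by cabling. Formula (2) gives
$$c(\omega\otimes\omega)=t\,\omega\otimes\omega,\qquad c(1\otimes\omega)=\omega\otimes1,\qquad c(\omega\otimes1)=1\otimes\omega.$$
Since $\varepsilon(\omega)=0$, it also gives the corresponding identities for the functionals. So a braid $\beta$ of clusters satisfies
$$\beta\omega_R=t^{w}\omega_{\beta R},\qquad\varepsilon_{\beta R}\circ\beta=t^{w}\varepsilon_R,\tag{7}$$
where $w$ is the signed number of crossings among the clusters starting in $R$.

For generic $x$, the full twist on $d$ strands fixes $F1$ and acts by $x^d$ on the reduced Burau representation. So on level one it is $u\mapsto x^du+\varepsilon(u)F1$. Specialising, the full twist $\theta_i$ of cluster $i$ acts on $W_1$ by $u\mapsto u+\varepsilon(u)\omega$. It is trivial on $W_0$.

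Fix $S=\{1,\dots,\ell\}$ and $T=\{\ell+1,\dots,2\ell\}$. If a monomial of level $\ell$ has positive level in every cluster of $S$, it has level exactly one in each. Hence
$$\prod_{i\in S}(\theta_i^k-1)=k^\ell\,\omega_S\otimes\varepsilon_S\quad\text{on }A_\ell\qquad(k\in\mathbb Z).\tag{8}$$

Let $U\subset A_\ell$ be the $K$-span of $B\omega_S$. Put
$$U_0=\{u\in U:\varepsilon_S(Bu)=0\},\qquad D=D_\ell=U/U_0.$$
The module $D$ is nonzero because
$$\varepsilon_S(\sigma_{\ell d}\,\omega_S)=x-1.\tag{9}$$
By (8), every nonzero submodule of $D\otimes_K\mathbb C$ contains $\omega_S$. So $D$ is absolutely irreducible. (This is the argument of James's submodule theorem.)

By (8) and Lemma 1, the function $\varphi(g)=\varepsilon_S(g\omega_S)$ satisfies $\overline{\varphi(g)}=(-1)^\ell\varphi(g^{-1})$. Therefore
$$h(g\omega_S,g'\omega_S)=\varphi(g'^{-1}g)$$
defines an invariant $(-1)^\ell$-Hermitian form on $U$, linear in the first variable, with radical $U_0$. By (7), $h(\cdot,\omega_R)=\varepsilon_R$ whenever $|R|=\ell$.

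**Theorem D.** *Assume $(H_\ell)$. Suppose that $\ell\ge2$ and $t^2\ne1$, or that $\ell=1$ and $t=1$. Let $G$ be the $K^+$-group $\mathrm{SU}(D,h)$ if $K\neq\mathbb Q$, and $\mathrm{Sp}(D,h)$ if $K=\mathbb Q$. Then $G$ has $K^+$-rank at least $2$, and the image $\Gamma$ of $B$ in $\mathrm{GL}(D)$ is commensurable with $G(\mathcal O_{K^+})$.*

Since level one does not involve $t$, the choice $t=1$ for $\ell=1$ only fixes the field of definition.

## 4. Unipotents from Brunnian braids

**Proposition 2.** *Under the hypotheses of Theorem D, some pure braid of clusters acts on $A_\ell$ as*
$$1+b\,\omega_T\otimes\varepsilon_S+b'\,\omega_S\otimes\varepsilon_T,\qquad b\ne0.$$

*Proof.* Call a graded subspace of $W$ *stable* if $F$ and all $E^{(r)}$ preserve it. By (2), pure braids preserve tensor products of stable subspaces, and (2) also computes their action on subquotients. If $u$ has level at most one and $Eu=0$, then $\langle u\rangle=\operatorname{span}\{F^ru:r\ge0\}$ is stable. This follows by specialising (4) for the vectors $1$ and $a_i$.

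For $\beta\in P_k$, consider a block
$$W_{i_1}\otimes\dots\otimes W_{i_k}\to W_{j_1}\otimes\dots\otimes W_{j_k}$$
of its action on $W^{\otimes k}$. It has three properties.

1. If $i_p=j_p=0$, the block equals that of $\beta$ with strand $p$ deleted. Indeed, crossings with the line $\langle1\rangle/\langle\omega\rangle$ are ordinary flips.
2. If $(i_p,j_p)=(0,1)$, its values have $\omega$ in position $p$. Indeed, $\langle1\rangle\cap W_1=K\omega$.
3. If $(i_p,j_p)=(1,0)$, it factors through $\varepsilon$ in position $p$. Indeed, $\langle u\rangle\cap W_0=0$ for $u\in\ker\varepsilon$.

Let $\beta\in P_{2\ell}$ be *Brunnian*, meaning that deleting any strand makes it trivial. By property 1, a block of $\beta-1$ vanishes unless $i_p+j_p\ge1$ for every $p$. So $\beta$ is trivial on levels below $\ell$. On level $\ell$, a nonzero block has $i_p+j_p=1$ for every $p$. Properties 2 and 3 then give
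$$\beta-1=\sum_{|R|=\ell}b_R(\beta)\,\omega_{R^c}\otimes\varepsilon_R.\tag{10}$$
Because $\beta$ is trivial on lower levels, (10) also holds on all of $A_\ell$.

*Some coefficient can be made nonzero.* We use induction on $\ell$. Fix $u\in W_1$ with $\varepsilon(u)=1$. By (2),
$$c^2(u\otimes1)=u\otimes1+1\otimes\omega,\tag{11}$$
which settles $\ell=1$.

Now let $k=2\ell$, and let $\beta\in P_k$ be Brunnian with $b_R(\beta)\ne0$. In $P_{k+2}$ put
$$\delta=\sigma_k^2,\qquad\gamma=\sigma_{k+1}^2,\qquad\beta'=\delta\beta\delta^{-1},\qquad\eta=\beta'\gamma\beta'^{-1}\gamma^{-1}.$$
Deleting one of the first $k$ strands kills $\beta'$, and deleting one of the last two kills $\gamma$. So $\eta$ is Brunnian.

Let $v=u_R\otimes u\otimes1$, where $u_R$ has $u$ in the positions of $R$ and $1$ elsewhere. Let $\mathrm{pr}$ extract the component that has level one in the positions $R^c\cup\{k+2\}$. Put $v^*=\omega_{R^c}\otimes1\otimes\omega$. By (11) and property 1,
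$$\mathrm{pr}(\beta'\gamma v)=b_R(\beta)\,v^*.$$

To compute $\mathrm{pr}(\gamma\beta'v)$, by (11) we need only the level one component of $\beta'(u_R\otimes u)$ in position $k+1$, modulo $\ker\varepsilon$. So we may replace that factor by
$$Q=W\Big/\Big(\langle1\rangle+\sum_{u'\in\ker\varepsilon}\langle u'\rangle\Big).$$
Here $Q_0=0$ and $Q_1=Ku$. On level $\ell+1$ of $W^{\otimes k}\otimes Q$, we therefore have
$$\beta-1=\sum_{R'}b_{R'}(\beta)\,(\omega_{R'^c}\otimes u)\otimes(\varepsilon_{R'}\otimes\varepsilon).$$
Since $Eu=0$ in $Q$, the vector $u$ obeys the same rule (7) as $\omega$. The index $k$ lies in exactly one of $R'$ and $R'^c$. So conjugation by $\delta$ multiplies each summand by $t^{2}$ or $t^{-2}$. Consequently
$$\mathrm{pr}\big((\eta-1)\gamma\beta'v\big)=\mathrm{pr}(\beta'\gamma v-\gamma\beta'v)=(1-t^{\pm2})\,b_R(\beta)\,v^*\ne0.$$
By (10) for $\eta$, this forces $b_{R\cup\{k+1\}}(\eta)\ne0$.

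*Removing the other terms.* After conjugating, we may assume $b_S(\beta)\ne0$. Operators of the form (10) have zero products. So those arising from Brunnian braids form an additive group, stable under conjugation by $P_{2\ell}$.

By (7), conjugation by $A_{ij}$ fixes the $R$-term if $R$ separates $i$ from $j$, and multiplies it by $t^{\pm2}$ otherwise. Apply $\prod(\operatorname{Ad}A_{ij}-1)$, taken over all pairs contained in $S$ or in $T$. This multiplies the terms $R=S,T$ by nonzero scalars and kills all the others. ∎

## 5. Proof of Theorem D

If $\ell$ is even then $K\ne K^+$, and we rescale $h$ by a purely imaginary number. So $h$ is now skew-Hermitian in all cases, and $h(\cdot,\omega_R)$ is a fixed nonzero multiple of $\varepsilon_R$.

The group $\Gamma$ preserves an $\mathcal O_K$-lattice. Its determinants are algebraic integers of absolute value $1$ in every embedding, hence roots of unity in $K$. So a finite index subgroup of $\Gamma$ lies in $G(\mathcal O_{K^+})$.

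Let $H\subset G(K^+)$ consist of the elements that fix $\omega_S$ and act trivially on $\omega_S^\perp/K\omega_S$. This is the unipotent radical of the stabiliser of the isotropic line $K\omega_S$. Choose $v_0$ with $\varepsilon_S(v_0)=1$. The map
$$\pi:H\to\omega_S^\perp/K\omega_S,\qquad g\mapsto gv_0-v_0,$$
is a surjective homomorphism. Its kernel consists of the transvections $v\mapsto v+\lambda h(v,\omega_S)\omega_S$ with $\lambda\in K^+$. If two elements have images $w,w'$, their commutator is the transvection with parameter $h(w,w')+\overline{h(w,w')}$, up to a fixed nonzero factor.

Let $\mathcal M$ be the $\mathbb Q$-span of $\pi(\Gamma\cap H)$. It is stable under every element of $\Gamma$ that fixes $\omega_S$. By Proposition 2, it contains the image of a nonzero multiple of $\omega_T$.

### Step 1: unipotents on an isotropic plane

Let $B'$ be the group of colour-preserving braids on the strands numbered above $(2\ell-1)d$. It fixes $\omega_S$. Consider the $\mathbb Q$-span of $B'\omega$ in the level one space of these strands. We claim that it is the $K_1$-span of their vectors $a_i$.

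It contains $(\sigma_{2\ell d}-1)\omega=(x-1)a_{2\ell d}$. Moreover,
$$(\sigma_i^2-1)a_{i-1}=(1-x_{i+1})a_i,\qquad(\sigma_i^2-1)a_{i+1}=(1-x_i)x_{i+1}a_i,\qquad\sigma_i^2a_i=x_ix_{i+1}a_i,$$
and $\sigma_ia_i=-xa_i$ for $i<n_0$. By the first two formulas, the $\mathbb Q$-spaces $\{\lambda\in K_1:\lambda a_i\text{ is in the span}\}$ are nonzero scalar multiples of one another. By the other two, they are stable under multiplication by $x$ and by all $x_ix_{i+1}$. So they equal $K_1$, which proves the claim.

For $\ell\ge2$, the crossing of the last two clusters fixes $\omega_S$ and multiplies $\omega_T$ by $t$. It follows that $\mathcal M$ contains the image of
$$\Omega=\omega_{T\setminus\{2\ell\}}\otimes\operatorname{span}_K\{a_i:i>(2\ell-1)d\}.$$
This subspace of $U$ contains $\omega_T$. The functional $\varepsilon_S$ vanishes on $\Omega$, whereas $\varepsilon_T$ does not. Hence $I=K\omega_S+K\omega_T$ is a totally isotropic *plane* in $D$, and $G$ has rank at least $2$.

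It also follows that $h|_\Omega\neq0$. Taking commutators, $\Gamma$ contains transvections along $\omega_S$ whose parameters span $K^+$ over $\mathbb Q$. By (7), the same holds along $\omega_T$.

Let $Z$ be the group of maps
$$v\mapsto v+\sum_{R,R'\in\{S,T\}}z_{RR'}\,h(v,\omega_{R'})\,\omega_R,\qquad (z_{RR'})\text{ Hermitian over }K.$$
It is a $\mathbb Q$-vector space containing $\pi^{-1}(K\omega_T)$. We have obtained both diagonal entries and the off-diagonal entry. So **$\Gamma\cap Z$ spans $Z$ over $\mathbb Q$.**

### Step 2: Zariski density

Let $\mathcal G$ be the identity component of the Zariski closure of $\Gamma$ in $\mathrm{GL}(D\otimes_K\mathbb C)$, and put $\Gamma^0=\Gamma\cap\mathcal G$. By Clifford's theorem, $D\otimes_K\mathbb C$ is a direct sum of irreducible $\Gamma^0$-modules.

By (8), the rank one operator $\omega_S\otimes\varepsilon_S$ lies in the span of $\Gamma^0$. So it is nonzero on exactly one summand $D'$. This summand has multiplicity one and contains $\omega_S$, and $\varepsilon_S$ kills the other summands. Thus $g\in B$ stabilises $D'$ whenever $g\omega_S\in K\omega_S$ or $\varepsilon_S(g\omega_S)\ne0$.

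The stabiliser of $D'$ therefore contains:

- the generators $\sigma_i$ inside clusters;
- all braids of the first $\ell$ clusters;
- all colour-preserving braids on the strands numbered above $\ell d$;
- the generator $\sigma_{\ell d}$, by (9).

These generate the crossing of clusters $\ell$ and $\ell+1$, and hence all braids of clusters. Conjugating $\sigma_{\ell d}$ by such braids gives the remaining $\sigma_{kd}$. So the stabiliser contains $B_{n_0}$. It also contains every $A_{n_0j}$, whose $B_{n_0}$-conjugates include all $A_{ij}$ with $i\le n_0<j$. It is therefore all of $B$, and $\mathcal G$ is irreducible.

By (T), $\mathcal G$ is special linear or symplectic. If $K=\mathbb Q$, it is $\mathrm{Sp}(h)$. If $K\ne\mathbb Q$, Hermitian matrices span all complex $2\times2$ matrices. By Step 1, $\operatorname{Lie}\mathcal G$ then contains both $\omega_T\otimes\varepsilon_S$ and $\omega_T\otimes\varepsilon_T$. In a symplectic Lie algebra, rank one operators with the same image are proportional. So in this case $\mathcal G$ is special linear.

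### Step 3: the whole unipotent radical

This step is a variant of a criterion of Venkataramana [V3]; compare [BDN] for the symplectic case. For $g\in\mathcal G$ put
$$f_g=\varepsilon_S(g\omega_T)\,g\omega_S-\varepsilon_S(g\omega_S)\,g\omega_T.$$
For $g\in\Gamma^0$, this vector lies in $gI\cap\omega_S^\perp$.

Suppose $g\in\Gamma^0$ and $\varepsilon_T(f_g)\ne0$. By Step 1, $\Gamma\cap gZg^{-1}$ contains a nontrivial transvection $s$ along $f_g$. It fixes $\omega_S$. So $\mathcal M$ contains the image of $(s-1)K\omega_T=Kf_g$.

These vectors $f_g$ span $\omega_S^\perp$. To see this, let $\psi$ be a linear form on $\omega_S^\perp$ vanishing on them. The polynomial $\psi(f_g)\varepsilon_T(f_g)$ vanishes on $\Gamma^0$, hence on $\mathcal G$. Any complex vector $f\in\ker\varepsilon_S$ not proportional to $\omega_S$ is of the form $f_g$: choose $g\in\mathcal G$ with $g\omega_S=f$ and $\varepsilon_S(g\omega_T)=1$, using Witt's theorem in the symplectic case. So $\psi\cdot\varepsilon_T=0$ on $\omega_S^\perp$. Since $\varepsilon_T|_\Omega\ne0$, we get $\psi=0$.

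Thus $\mathcal M=\omega_S^\perp/K\omega_S$. Together with the transvections of Step 1, this shows that $\Gamma$ contains a finite index subgroup of the integral points of $H$. By (9), the conjugate of $H$ by $\sigma_{\ell d}$ is opposite to $H$. Now (U) proves Theorem D. ∎

## 6. Products of determinants lie in $U$

For $\mu\in\mathbb N^n$, let $A_\ell(\mu)\subset A_\ell$ be spanned by the monomials $y^k$ with $k_p\le\mu_p$ for all $p$. Put $a=y\otimes1-1\otimes y$. By (1), the following operations commute with $E$:

- *merging* two adjacent factors, $y^i\otimes y^j\mapsto y^{i+j}$;
- *inserting a cup*, $u\otimes v\mapsto t^{-|u|}u\otimes a\otimes v$.

Suppose $|\mu|=\sum\mu_p\ge2\ell$. A *cup vector* is the result of $\ell$ successive insertions into $1^{\otimes(|\mu|-2\ell)}$. It corresponds to a diagram of $\ell$ noncrossing arcs on $|\mu|$ points, with no unmatched point under an arc. It is a sum of $2^\ell$ monomials with unit coefficients, one for each choice of an endpoint of every arc.

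Merge consecutive blocks of sizes $\mu_1,\dots,\mu_n$, an empty block giving a factor $1$. Let $L_\ell(\mu)$ be the span of the merged cup vectors. The next lemma is an integral form of the first fundamental theorem for $\mathrm{SL}_2$, proved with Rumer's basis.

**Lemma 3.** *Over $\mathbb Z[t^{\pm1}]$, and hence over $\Lambda$, we have $L_\ell(\mu)=\ker E\cap A_\ell(\mu)$, and this is a direct summand of $A_\ell(\mu)$. Over the fraction field, $E:A_\ell(\mu)\to A_{\ell-1}(\mu)$ is onto.*

*Proof.* At $t=1$, $E$ is the raising operator on $\bigotimes_p\operatorname{Sym}^{\mu_p}\mathbb Q^2$. It is onto in this range, so it is generically onto.

Consider the diagrams with no arc inside a block. Such a diagram is determined by the numbers $k_p$ of right endpoints in the blocks. These are subject only to
$$\sum_p k_p=\ell,\qquad 0\le k_p\le\min\Big(\mu_p,\sum_{i<p}(\mu_i-2k_i)\Big).$$
By the Clebsch–Gordan rule, the number of such diagrams is $\operatorname{rk}A_\ell(\mu)-\operatorname{rk}A_{\ell-1}(\mu)$. This is the rank of the kernel.

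In the vector of such a diagram, $y^k$ is the unique monomial maximising $\sum_p pk_p$, and its coefficient is a unit. By triangularity, these vectors form a basis of a direct summand. The summand lies in the kernel and has the same rank, so it equals the kernel. ∎

We now specialise to $(H_\ell)$.

**Proposition 4.** *If $x_pt^j\ne1$ for all $p$ and all $0\le j<\mu_p$, then $L_\ell(\mu)\subset U$.*

*Proof.* Transport $U$ by braids to every ordering of the colours. This is well defined because $U$ is $B$-stable. We prove the statement for all orderings at once.

Deleting unmatched points reduces us to $|\mu|=2\ell$. Call strand $p$ *idle* if $\mu_p=0$, and *active* otherwise. Since $c(u\otimes1)=1\otimes u$, idle strands can be moved freely. We use downward induction on the number of active strands of colour $x$.

Suppose first that this number is $2\ell$. Since $c(u\otimes a)=Xt^{|u|}a\otimes u$, every cup vector is a scalar multiple of a braid translate of $a^{\otimes\ell}\otimes1\otimes\dots\otimes1$, with the cups on strands of colour $x$. This last vector lies in $U$. To obtain it from $\omega_S$, put an idle strand of colour $x$ after each cluster of $S$. Apply $\sigma_i-1$ to that strand and the last strand of the cluster. Then move the idle strands to the right.

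Otherwise, some strand $p$ has $k=\mu_p\ge2$, or has $k=\mu_p=1$ and colour different from $x$. Move an idle strand of colour $x$ immediately to its left. The two strands now occupy positions $i,i+1$, with colours $(x,x_p)$ and bounds $(0,k)$.

Starting from the ordering $(x_p,x)$, consider $\sigma_i$ and the map $\mathrm m:y^j\otimes y^{j'}\mapsto1\otimes y^{j+j'}$. By (3),
$$c(y^j\otimes1)=1\otimes y^j,\qquad c(y^j\otimes y)=x_pt^j\,y\otimes y^j+(1-x_pt^j)\,1\otimes y^{j+1}.$$
So $\sigma_i-(1-x_pt^{k-1})\,\mathrm m$ maps $A_\ell(\dots,k-1,1,\dots)$ into $A_\ell(\dots,1,k-1,\dots)$. It commutes with $E$ over $\Lambda$, so by Lemma 3 it does the same for the spaces $L_\ell$.

By definition, $\mathrm m$ maps $L_\ell(\dots,k-1,1,\dots)$ onto $L_\ell(\dots,0,k,\dots)$. Since $x_pt^{k-1}\ne1$, we obtain
$$L_\ell(\dots,0,k,\dots)\subset\sigma_iL_\ell(\dots,k-1,1,\dots)+L_\ell(\dots,1,k-1,\dots).$$
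Both spaces on the right have one more active strand of colour $x$, so they lie in $U$. ∎

## 7. Proofs of the main results

### 7.1 Reduction to composition factors

All representations considered below preserve lattices. For a representation of $P_n$, regarded over $\mathbb Q$, let $\mathbf G$ be the identity component of the Zariski closure of the image. Call the representation *good* if:

- the radical of $\mathbf G$ is unipotent, and
- each $\mathbb Q$-simple adjoint quotient of $\mathbf G$ has $\mathbb Q$-rank at least $2$, and the part of the image lying in $\mathbf G$ projects onto an arithmetic subgroup of that quotient.

Representations with finite image are good. By Theorem D and Borel density, $D_\ell$ is good if $\ell=1$ or $t^2\neq1$.

Direct sums of good representations are good. Indeed, the radical maps into the radicals for the two summands, so it is unipotent. The kernels on the two summands are commuting normal subgroups, so each simple adjoint quotient kills one of them.

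Passing to quotients of $\mathbf G$, goodness is preserved by subquotients, duals, tensor products and extension of scalars. It is preserved by extensions of representations, since the kernel on the associated graded is unipotent. It depends only on the image group, so it is also unaffected by reordering the colours, or by composing with an automorphism or a surjection of pure braid groups.

**Lemma 5.** *A good representation has arithmetic image.*

*Proof.* Pass to a finite index subgroup $\Delta$ of the image that lies in $\mathbf G$.

First consider an adjoint semisimple group $\mathbf G'\times\mathbf G''$, with $\mathbf G''$ being $\mathbb Q$-simple. By induction on the number of factors, both projections of $\Delta$ are arithmetic. The group $\Delta\cap\mathbf G''$ is normal in the second projection. By (M), it is trivial or of finite index. If it were trivial, $\Delta$ would be isomorphic to its first projection. Then (M) would bound the dimension of its Zariski closure by $\dim\mathbf G'$, a contradiction. So $\Delta$ is arithmetic.

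In general, let $\mathbf R$ be the unipotent radical. By the case just treated and an isogeny, the image of $\Delta$ in $\mathbf G/\mathbf R$ is arithmetic. Let $\mathbf R'$ be the Zariski closure of $\Delta\cap\mathbf R$, which is normal in $\mathbf G$. The image of $\Delta$ in $\mathbf G/\mathbf R'$ injects into $\mathbf G/\mathbf R$. So (M) gives $\dim\mathbf G/\mathbf R'\le\dim\mathbf G/\mathbf R$, and $\mathbf R'=\mathbf R$.

A Zariski dense subgroup of $\mathbf R(\mathbb Z)$ has finite index [Ra, Chapter II]. Hence $\Delta$ is arithmetic. ∎

### 7.2 Tensor products of simple modules

Let $e$ be the order of $t$, and let $z_p$ be multiplication by $y_p^e$. We have
$$\binom{b+e}r_t=\binom br_t+\binom b{r-e}_t,\qquad (z)_e=1-z^e.$$
When all colours equal $x$, (3) therefore gives
$$\sigma_iz_i=z_{i+1}\sigma_i,\qquad\sigma_iz_{i+1}=\big(x^ez_i+(1-x^e)z_{i+1}\big)\sigma_i.\tag{12}$$
So braids act on $\bar A=\bar V^{\otimes n}$, where $\bar V=K[y]/(y^e)$. This is the familiar truncation at a root of unity; compare [It].

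**Proposition 6.** *Assume $(H_\ell)$ and $e\ge3$. In each of the following cases, $Y_j$ is good for all $j\le\ell$.*

*(a) All colours equal $x\notin\langle t\rangle$, and $Y_j=\bar A_j$.*

*(b) The colours are $x_p=t^{-\mu_p}$ with $1\le\mu_p<e$, and $Y_j=A_j(\mu)$.*

In case (b), $Y_j$ is a submodule because $Fy^{\mu_p}=0$ on strand $p$.

*Proof.* We use induction on $j$, the case $j=0$ being trivial. Let $U'$ be the image in $Y_j$ of the module $U$ for level $j$. We first show that $Y_j/U'$ is good.

In case (a), (5) shows that setting $y_n=0$ is injective on $\ker E\subset Y_j$. The image of $L_j$ already maps onto the whole truncated level $j$ space in $n-1$ variables. So the image of $L_j$ equals $\ker E$. Proposition 4 with $\mu=(j,\dots,j)$ gives $U'\supset\ker E$. Thus $Y_j/U'$ is a subquotient of $Y_{j-1}$.

In case (b), Proposition 4 gives $U'\supset L_j(\mu)$. By Lemma 3, the modules $Y_j/L_j(\mu)$ and $Y_{j-1}$ have the same character for generic $t$ with $x_p=t^{-\mu_p}$. So they have the same composition factors after specialisation.

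In both cases, the form (6) is defined and nondegenerate on $Y_j$. The functional $(\omega_S,\cdot)$ is a nonzero multiple of $\varepsilon_S$. Since $B$ is closed under reversal, it follows that
$$U'/(U'\cap U'^\perp)\cong D_j,$$
which is good. The module $U'^\perp$ is the dual of $Y_j/U'$, twisted by the automorphism $\beta\mapsto(\beta^{\rm rev})^{-1}$, so it is good too. Hence all three quotients of the filtration $0\subset U'\cap U'^\perp\subset U'\subset Y_j$ are good. ∎

### 7.3 Proof of Theorem A

By Lemma 5, it suffices to prove that $A_\ell$ is good. This also handles every integral form of the Lawrence representation, since their specialisations have the same composition factors.

First, $A_1(x)$ is good. It does not depend on $t$, so we may apply Proposition 6(a) with $t$ of odd prime order. Likewise $A_1(x^e)$ is good: either $x^e=1$ and the image is finite, or $x^e$ has order between $2$ and $d$.

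By (12), the powers of the ideal $(z_1,\dots,z_n)$ filter $A_\ell$, with quotients
$$\operatorname{Sym}^kA_1(x^e)\otimes\bar A_{\ell-ek}.$$
So it remains to show that $\bar A_{\ell'}$ is good for $\ell'\le\ell$.

- If $e=1$, then $\bar A=K$.
- If $e=2$, then (3) identifies $\bar A_{\ell'}$ with $\bigwedge^{\ell'}A_1(x)$.
- If $e\ge3$ and $x\notin\langle t\rangle$, apply Proposition 6(a).

The remaining case is $e\ge3$ and $x=t^{-m}$ with $1\le m<e$. The span $V(m)$ of $1,\dots,y^m$ in $\bar V$ is stable under $E$ and $F$. If $m=e-1$ it is all of $\bar V$, and Proposition 6(b) applies.

Otherwise put $m'=e-m-2$ and $x'=t^{-m'}=xt^{2(m+1)}$. The quotient $\bar V/V(m)$ has a basis $u_0,\dots,u_{m'}$, with $u_k$ proportional to $y^{m+1+k}$, such that
$$Eu_k=[k]u_{k-1},\qquad Fu_k=(1-x't^k)u_{k+1}.$$
It is thus $V(m')$ of colour $x'$, with its level shifted by $m+1$.

Filter every tensor factor in this way. The resulting pieces are $P_n$-modules indexed by shifts $s_p\in\{0,m+1\}$. In such a piece, let $k_p$ denote the unshifted levels, and rescale the basis vectors by $t^{-\sum_{p<p'}k_ps_{p'}}$. By (2), a crossing with shifts $s,s'$ then becomes $x^{s'}t^{ss'}$ times the unshifted coloured crossing.

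Hence a piece of $\bar A_{\ell'}$ with $r$ shifted strands is a character of finite order tensored with $A_j(\mu)$, where
$$\mu_p\in\{m,m'\},\qquad j=\ell'-r(m+1).$$
If $m'=0$, the shifted strands braid trivially in $A_j(\mu)$, and we delete them. At least $n-r\ge2jd+1$ strands have colour $x$. So the piece is trivial up to a character if $j=0$, and is good by Proposition 6(b) if $j\geq1$. ∎

### 7.4 Proofs of Theorem B and Corollary C

Under the hypotheses of Theorem B, Proposition 4 with $\mu=(\ell,\dots,\ell)$ gives $U=L_\ell$. By (5), this is the whole kernel of the specialised operator $E$. The form (6) is nondegenerate on $A_\ell$ and on $A_{\ell-1}$. Therefore
$$U_0=U\cap U^\perp=\ker E\cap FA_{\ell-1}.$$
Generically, $A_{\ell-1}=\bigoplus_{j<\ell}F^{\ell-1-j}L_j$. By (4) and specialisation, the eigenvalues of $EF$ on $A_{\ell-1}$ are
$$[\ell-j]\,(1-x^nt^{\ell+j-1}),\qquad0\le j<\ell.$$
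They are nonzero by hypothesis. So $U_0=0$ and $L_\ell=D_\ell$. Theorem D now gives Theorem B, after rescaling $h$ to be Hermitian.

For Corollary C, take $x=t^{-1}$. Then $A_\ell(1,\dots,1)$ is a weight space in the tensor power of the two-dimensional quantum module. Its submodule $L_\ell(1,\dots,1)$ is the Specht module of shape $(n-\ell,\ell)$. Both are submodules of $A_\ell$, so Theorem A applies. ∎

## 8. The hypothesis $x\ne1$ is necessary

Take $x=1$, $\ell=5$, and $t$ of order $36$. The filtration of §7.3 applies with $m=0$. Up to characters of finite order, the pieces of $A_k$ for $k\le5$ are the level $k-r$ spaces on $r$ strands of colour $t^2$, with the other strands forgotten.

For every $n\ge4$, the reduced Burau representation of $P_4$ at a primitive $18$th root of unity therefore occurs in $A_5$, up to a character. It does not occur in $A_4$, whose pieces are one-dimensional or factor projectively through $P_3$. The character of $L_5$ is the difference of those of $A_5$ and $A_4$, so it occurs in $L_5$.

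This Burau representation has non-arithmetic image [Mc; see also V2, §1]. Arithmeticity passes to subquotients [Ra, Corollary 10.14]. So $L_{n,5}(1,t)$ has non-arithmetic image for all $n\ge4$.
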